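\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}

\title{Smooth sphere bundles do not determine vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The unit spheres of a real vector bundle form a smooth fiber bundle. We show that in every even rank at least $8$ there are non-isomorphic vector bundles over a product of two spheres whose sphere bundles are smoothly isomorphic. In odd rank, an oriented vector bundle is determined by its smooth sphere bundle away from the prime $2$. We also deduce that for odd $n\ge 7$ no retraction $\Diff^+(S^n)\to SO(n+1)$ is an H-map.
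\end{abstract}

\maketitle

\section{Introduction}

A real vector bundle $V$ of rank $n+1$ has a unit sphere bundle $S(V)$. This is a smooth $S^n$-bundle, that is, a fiber bundle with structure group $\Diff(S^n)$. The passage from $V$ to $S(V)$ is represented by the map $BO(n+1)\to B\Diff(S^n)$, and comparing the two kinds of bundles is a basic problem in differential topology. The map is a homotopy equivalence for $n\le 3$ \cite{Hat,Sm}. In high dimensions there are many results on smooth sphere bundles which come from no vector bundle, e.g.\ \cite{ABK,GR}. This paper is concerned with uniqueness instead of existence. Isomorphisms of bundles will always cover the identity of the base.

\begin{question}
\label{question}
If $S(V)$ and $S(W)$ are isomorphic as smooth bundles, are $V$ and $W$ isomorphic?
\end{question}

Several classical facts point to a positive answer. There is a homotopy equivalence
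\begin{equation}
\label{splitting}
\Diff(S^n)\simeq O(n+1)\times\Diff_\partial(D^n)
\end{equation}
as in \cite{ABK}, so $O(n+1)\to\Diff(S^n)$ is injective on homotopy groups. If $S(V)$ has a section, then $V$ is the sum of a trivial line and the pullback of the vertical tangent bundle along the section. So the answer is positive in this case, and in particular over complexes of dimension at most $n$. It is also positive for the analogous question on orthogonal representations, by a theorem of de Rham \cite{dR}.

For topological bundles the answer is negative. Milnor \cite{M} found non-trivial vector bundles over Moore spaces which are trivial as bundles of Euclidean spaces, and Crowley, Schick, and Steimle \cite{CSS} found one over $S^{17}$. Adding a trivial line gives topologically trivial sphere bundles, but these have sections and so say nothing about Question \ref{question}. The possibility of a negative answer in the smooth case is pointed out in \cite{F}, but we know of no earlier example. We prove the following.

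\begin{theorem}
\label{main}
The following statements hold:
\begin{enumerate}
\item if $n\ge 7$ is odd, then there are non-isomorphic vector bundles of rank $n+1$ over a product of two spheres whose sphere bundles are isomorphic as smooth bundles;
\item if $n$ is even and $V,W$ are oriented vector bundles of rank $n+1$ over a CW complex $X$ whose sphere bundles are isomorphic as oriented smooth bundles, then their classifying maps are homotopic as maps $X\to BSO(n+1)[\frac12]$.
\end{enumerate}
\end{theorem}

The examples in (1) are explicit. Every odd $n\ge 7$ equals $4j-1$ or $4j+1$ for some $j\ge 2$. By \cite{Z} there is a prime $p$ modulo which $2$ has order $2j-1$. Then $2(2j-1)$ divides $p-1$, so $p\ge 4j-1$. Thus (1) is contained in the next theorem.

\begin{theorem}
\label{main explicit}
Let $j\ge 2$, let $n$ be $4j-1$ or $4j+1$, and let $p\ge 4j-1$ be a prime dividing $2^{2j-1}-1$. Put $d=4jp-n-3$. Then there are pairwise non-isomorphic vector bundles $V_0,\ldots,V_{p-1}$ of rank $n+1$ over $S^d\times S^{n+1}$ whose sphere bundles are all isomorphic as smooth bundles. The bundle $V_0$ is the pullback of the tangent bundle of $S^{n+1}$.
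\end{theorem}

The first cases are as follows.

\renewcommand{\arraystretch}{1.2}
\begin{center}
\begin{tabular}{c|cccc}
\hline
rank&$8$&$10$&$12$&$14$\\
$p$&$7$&$7$&$31$&$31$\\
base&$S^{46}\times S^8$&$S^{44}\times S^{10}$&$S^{358}\times S^{12}$&$S^{356}\times S^{14}$\\\hline
\end{tabular}
\end{center}

The starting point of the proof is Milnor's observation that a generator $\epsilon$ of $\pi_{4j-1}(SO)$ becomes divisible by $p$ in the homeomorphism group. We compose $\epsilon$ with an element of order $p$ in the homotopy of $S^{4j-1}$ whose double suspension vanishes. The composite is non-trivial in $SO(n+1)$ by the mod $p$ decomposition. The vanishing of the double suspension makes it topologically trivial even after twisting by the tangent bundle of $S^{n+1}$. Finally we multiply by the Euler class of this tangent bundle. The resulting twist disappears on the total space of the sphere bundle, which is where the obstructions of smoothing theory lie.

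The same construction shows that \eqref{splitting} cannot be made multiplicative, however the projection is chosen. A superscript $+$ indicates the subgroup of orientation preserving maps.

\begin{corollary}
\label{H-map}
For odd $n\ge 7$, no left homotopy inverse of the inclusion $SO(n+1)\to\Diff^+(S^n)$ is an H-map. In particular, $BSO(n+1)\to B\Diff^+(S^n)$ has no left homotopy inverse.
\end{corollary}

We do not know whether there are examples for $n=5$, or $2$-primary examples for even $n\ge 4$.

\section{The double suspension}

In this section $p$ is an odd prime and $3\le k<p$. Spaces and maps are based. Write $S=S^{2k-1}$, and let $q\colon C\to S$ be the homotopy fiber of the double suspension $E^2\colon S\to\Omega^2\Sigma^2S$. We recall the following from \cite[Chapter XIII]{T}.

\begin{lemma}
\label{w}
The $p$-primary component of $\pi_{2kp-3}(C)$ is cyclic of order $p$. If $u$ is a generator, then
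$$w=q_*(u)\in\pi_{2kp-3}(S^{2k-1})$$
is non-trivial. Moreover, $E^2\colon\pi_{2kp-5}(S^{2k-3})_{(p)}\to\pi_{2kp-3}(S^{2k-1})_{(p)}$ is zero.
\end{lemma}

Since $S_{(p)}$ is an H-space, a self-map of $S$ of degree $p$ sends $w$ to $pw=0$. So $a\circ w=0$ whenever $a$ is divisible by $p$. The next proposition says that divisibility need only be checked modulo a double loop space.

\begin{proposition}
\label{divisible}
Let $\pi\colon F\to Y$ be the homotopy fiber of a map $\partial\colon Y\to\Omega^2Z$, and let $a\in\pi_{2k-1}(F)$. If $\pi_*(a)$ is divisible by $p$, then $a\circ w=0$.
\end{proposition}

\begin{proof}
A point of $F$ is a pair $(y,\lambda)$, where $\lambda$ is a path from the base point to $\partial(y)$, and similarly for $C$. For a map $f\colon S\to Y$, let $\bar f\colon\Omega^2\Sigma^2S\to\Omega^2Z$ be the double loop of the adjoint of $\partial\circ f$. Then $\bar f\circ E^2=\partial\circ f$, so there is a map
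$$\Phi(f)\colon C\to F,\qquad(x,\gamma)\mapsto(f(x),\bar f\circ\gamma).$$
Its homotopy class depends only on that of $f$. A self-map $g$ of $S$ induces a self-map $C(g)$ of $C$ such that
$$q\circ C(g)=g\circ q\quad\text{and}\quad\Phi(f\circ g)=\Phi(f)\circ C(g).$$

Write a representative of $a$ as $x\mapsto(f(x),t\mapsto h_t(x))$, where $h_t\colon S\to\Omega^2Z$ is a homotopy from the constant map to $\partial\circ f$. Let $\bar h_t$ be the double loop of the adjoint of $h_t$. For $(x,\gamma)\in C$, the square $(s,t)\mapsto\bar h_t(\gamma(s))$ is constant on the edges $s=0$ and $t=0$. Its other two edges are the paths $\bar f\circ\gamma$ and $t\mapsto h_t(x)$. These squares give a homotopy
$$\Phi(f)\simeq a\circ q.$$

By assumption $f\simeq\xi\circ g$ for some $\xi\colon S\to Y$, where $g$ has degree $p$. By Lemma \ref{w}, $C(g)_*(u)$ is a multiple of $u$. Its image under $q_*$ is $g\circ w=0$, whereas $q_*(u)\ne 0$. Hence $C(g)_*(u)=0$, and so
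$$a\circ w=\Phi(f)_*(u)=\Phi(\xi)_*C(g)_*(u)=0$$
as claimed.
\end{proof}

\section{Homotopy calculation}

Let $j,n,p$ be as in Theorem \ref{main explicit}, and let $w\in\pi_{4jp-3}(S^{4j-1})$ be the element of Lemma \ref{w} for $k=2j$. Since $p\ge 4j-1$ and $j\ge 2$, we have
\begin{equation}
\label{range}
4j+3\le 2p-3.
\end{equation}
Recall that the positive stems of a $p$-local odd sphere vanish below $2p-3$. The stem $2p-3$ is generated by $\alpha_1$, which is an iterated suspension of an element of $\pi_{2p}(S^3)$ \cite{T}.

For odd $r$ we have $SO(r+2)/SO(r)\simeq_{(p)}S^{2r+1}$. Since $n$ is odd, it follows that
\begin{equation}
\label{stable}
\pi_i(SO(n))_{(p)}\xrightarrow{\ \cong\ }\pi_i(SO)_{(p)}\qquad(i<2n).
\end{equation}
In particular $\pi_{4j-1}(SO(n))_{(p)}\cong\Z_{(p)}$.

\begin{lemma}
\label{projection}
There is a map $\rho\colon SO(n)_{(p)}\to S^{4j-1}_{(p)}$ which is an isomorphism on $\pi_{4j-1}$.
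\end{lemma}

\begin{proof}
The mod $p$ cohomology of $SO(n)$ is an exterior algebra on generators of degrees $3,7,\ldots,2n-3$. By the mod $p$ decomposition \cite{Har,MNT}, $SO(n)_{(p)}$ is a product of simply connected spaces, each of which carries the generators in one residue class of degrees modulo $2p-2$. Every degree in the list differs from $4j-1$ by at most $4j$, which is less than $2p-2$. So the factor carrying the generator of degree $4j-1$ is a sphere, and we let $\rho$ be the projection onto it.
\end{proof}

Let $\STop(n)$ be the group of orientation preserving homeomorphisms of $\R^n$. The following is the divisibility behind Milnor's examples \cite{M}.

\begin{lemma}
\label{Milnor}
Every element in the image of $\pi_{4j-1}(SO(n))_{(p)}\to\pi_{4j-1}(\STop(n))_{(p)}$ is divisible by $p$.
\end{lemma}

\begin{proof}
The map $\Top(n)/O(n)\to\Top/O$ is $(n+1)$-connected \cite[Essay V, \S5]{KS}, and $4j\le n+1$. So by \eqref{stable} and the five lemma,
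$$\pi_{4j-1}(\STop(n))_{(p)}\cong\pi_{4j-1}(\STop)_{(p)},$$
and it suffices to prove the stable statement. By \eqref{range} the stable stems $4j-1$ and $4j$ have no $p$-torsion. Hence
$$\pi_{4j-1}(\STop)_{(p)}\cong\pi_{4j}(G/\Top)_{(p)}\cong\Z_{(p)}.$$
Since $\pi_{4j-2}(SO)=0$, the cokernel of $\pi_{4j-1}(SO)\to\pi_{4j-1}(\STop)$ is $\pi_{4j-1}(\Top/O)$, the group of homotopy $(4j-1)$-spheres \cite{KS}. Its order is divisible by $2^{2j-1}-1$ \cite{KeM}, hence by $p$. Thus the image lies in $p\Z_{(p)}$.
\end{proof}

Let $T$ be the tangent bundle of $S^{n+1}$ and $\tau\in\pi_n(SO(n+1))$ its clutching class. Since $n$ is odd, $\tau$ projects to a map of degree $\pm2$ on $S^n=SO(n+1)/SO(n)$. Therefore
\begin{equation}
\label{decomposition}
\pi_*(SO(n+1))_{(p)}=\pi_*(SO(n))_{(p)}\oplus\tau_*\pi_*(S^n)_{(p)}.
\end{equation}
We extend $\rho_*$ to $\pi_*(SO(n+1))_{(p)}$ by zero on the second summand. We write $\langle-,-\rangle$ for the Samelson product.

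\begin{lemma}
\label{Samelson}
In $\pi_*(SO(n+1))_{(p)}$ the following hold:
\begin{enumerate}
\item $\langle b,\tau\rangle=0$ for all $b\in\pi_{4j-1}(SO(n))_{(p)}$;
\item $\rho_*\langle b,\tau\rangle=0$ for all $b\in\pi_{4jp-n-3}(SO(n+1))_{(p)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider conjugation by the reflection in the $(n+1)$-st coordinate. It fixes $SO(n)$ pointwise. It acts on the fibration $SO(n+1)\to SO(n+2)\to S^{n+1}$ with degree $-1$ on the base, so it sends $\tau$ to $-\tau$. Thus the summands in \eqref{decomposition} are its eigenspaces for $1$ and $-1$, respectively. Since conjugation preserves Samelson products,
\begin{equation}
\label{odd part}
\langle\pi_*(SO(n))_{(p)},\tau\rangle\subset\tau_*\pi_*(S^n)_{(p)}.
\end{equation}
This proves (1), because $\pi_{n+4j-1}(S^n)_{(p)}=0$ by \eqref{range}.

For (2), by \eqref{decomposition} and \eqref{odd part} we may assume $b=\tau\circ y$. The element $\langle\tau,\tau\rangle$ is fixed by the conjugation, so it lies in $\pi_{2n}(SO(n))_{(p)}$. Hence
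$$\rho_*\langle b,\tau\rangle=\pm(\rho_*\langle\tau,\tau\rangle)\circ\Sigma^ny.$$
The class $\rho_*\langle\tau,\tau\rangle$ lies in the stem $2n-4j+1\le 4j+3$. By \eqref{range} it is zero or a multiple of $\alpha_1$, and in either case it is a double suspension. So $\rho_*\langle b,\tau\rangle\in\pi_{4jp-3}(S^{4j-1})_{(p)}$ is a double suspension, and it vanishes by Lemma \ref{w}.
\end{proof}

We now collect what will be used later. The statement is integral.

\begin{proposition}
\label{epsilon}
There is $\epsilon\in\pi_{4j-1}(SO(n+1))$ with the following properties:
\begin{enumerate}
\item $\langle\epsilon,\tau\rangle=0$;
\item the image of $\epsilon$ in $\pi_{4j-1}(\Homeo^+(S^n))$ is divisible by $p$;
\item if $i$ is prime to $p$, then $i(\epsilon\circ w)$ is not of the form $\langle b,\tau\rangle$ with $b\in\pi_*(SO(n+1))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\epsilon\in\pi_{4j-1}(SO(n))$ which is a generator after localizing at $p$, and regard it as an element of $\pi_{4j-1}(SO(n+1))$. One-point compactification gives a homomorphism $\STop(n)\to\Homeo^+(S^n)$ extending the inclusion $SO(n)\to SO(n+1)$. So (1) and (2) hold $p$-locally by Lemmas \ref{Milnor} and \ref{Samelson}. They hold integrally after multiplying $\epsilon$ by an integer prime to $p$. By Lemma \ref{projection}, $\rho_*(\epsilon\circ w)$ is a unit multiple of $w\ne0$. Thus (3) follows from Lemma \ref{Samelson}.
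\end{proof}

\section{Smoothing sphere bundles}

In this section $n\ge 5$ is any odd integer and $d\ge 1$. Put $X=S^d\times S^{n+1}$ and $N=d+n+1$. Let $K$ be one of the groups
$$SO(n+1)\subset\Diff^+(S^n)\subset\Homeo^+(S^n),$$
where classifying spaces are formed from singular complexes. Let $t\colon S^{n+1}\to BK$ be induced by the classifying map of $T$, and let $\M(K)$ be the space of free maps $S^{n+1}\to BK$ with base point $t$. The fiber of the evaluation $\mathrm{ev}\colon\M(K)\to BK$ is identified with $\Omega^{n+1}BK$ by translation. So there is a homotopy fibration sequence
\begin{equation}
\label{evaluation}
\Omega\M(K)\xrightarrow{\Omega\mathrm{ev}}K\xrightarrow{\ \partial\ }\Omega^{n+1}BK\to\M(K)\xrightarrow{\mathrm{ev}}BK
\end{equation}
which is natural in $K$. On homotopy groups $\partial_*(b)=\pm\langle b,\tau\rangle$ \cite{L}.

For $\kappa\in\pi_{N-1}(K)=\pi_N(BK)$, define
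$$f_\kappa\colon X\xrightarrow{\text{pinch}}X\vee S^N\xrightarrow{\mathrm{pr}_2\vee1}S^{n+1}\vee S^N\xrightarrow{(t,\kappa)}BK,$$
where the first map pinches off a sphere from the top cell. The following is a special case of a theorem of Barcus and Barratt \cite{BB}.

\begin{lemma}
\label{classification}
If $f_\kappa$ and $f_{\kappa'}$ are homotopic as based maps, then $\kappa-\kappa'=\langle b,\tau\rangle$ for some $b\in\pi_d(K)$.
\end{lemma}

\begin{proof}
The pinch map defines an action of $\pi_N(BK)$ on based homotopy classes of maps $X\to BK$, so we may assume $\kappa'=0$. A homotopy from $f_\kappa$ to $t\circ\mathrm{pr}_2$ restricts on $*\times S^{n+1}$ to a self-homotopy of $t$. This extends over $X$ by means of $\mathrm{pr}_2$. Composing with the reverse of the extension, we may assume that the homotopy is relative to $*\times S^{n+1}$. Then the adjoint of $f_\kappa$ is trivial in $\pi_d(\M(K))$. Up to sign, this adjoint is the image of $\kappa\in\pi_d(\Omega^{n+1}BK)$. Hence $\kappa$ lies in the image of $\partial_*$.
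\end{proof}

We next recall smoothing theory. Let $P\to X$ be a topological $S^n$-bundle. A \emph{smoothing} of $P$ is a reduction of its structure group to $\Diff(S^n)$. The vertical tangent microbundle of $P$ is classified by a map $P\to B\Top(n)$, and a smoothing determines a lift of this map to $BO(n)$. For $n\ge 5$, the space of smooth structures on a closed topological $n$-manifold is weakly equivalent to the space of such lifts of its tangent microbundle, naturally with respect to homeomorphisms. See \cite{BL} and \cite[Essay V]{KS}, and also \cite{ST}. Applied to the fibers of $P$, this gives the following.

\begin{theorem}
\label{smoothing}
Suppose that two smoothings of $P\to X$ agree over a subcomplex $A$, and that their lifts are homotopic through lifts relative to $P|_A$. Then their classifying maps $X\to B\Diff(S^n)$ are homotopic relative to $A$. If $P$ is oriented, the same holds for $B\Diff^+(S^n)$.
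\end{theorem}

The next proposition turns a topological isomorphism into a smooth one. The factor $2$ in it is the Euler number of $T$.

\begin{proposition}
\label{Euler}
Let $\theta\in\pi_N(\M(SO(n+1)))$ and $\kappa=\mathrm{ev}_*(\theta)$. If $\theta$ is trivial in $\pi_N(\M(\Homeo^+(S^n)))$, then $f_{2\kappa}$ and $f_0$ are homotopic as based maps $X\to B\Diff^+(S^n)$.
\end{proposition}

\begin{proof}
Let $Q=S(T)$ be the space of orthonormal pairs $(x,v)$ in $\R^{n+2}$, with projection $\pi(x,v)=x$ to $S^{n+1}$. The adjoint of $\theta$ classifies a vector bundle $U$ over $S^N\times S^{n+1}$. It restricts to $T$ over $*\times S^{n+1}$, and to the bundle classified by $\kappa$ over $S^N\times*$. By assumption there is an isomorphism of topological bundles
$$S(U)\cong S^N\times Q$$
which is the identity over $*\times S^{n+1}$. The vertical tangent microbundle of $S^N\times Q$ is pulled back from that of $Q$. So the smoothing given by $S(U)$ determines a lift
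$$\ell\colon S^N\times Q\to BO(n)$$
of the composite $S^N\times Q\xrightarrow{\mathrm{pr}_2}Q\to B\Top(n)$. Its restriction to $*\times Q$ is the lift $\ell_0$ of the standard smoothing of $Q$.

Write $S^d=(\R^{d-1}\times\R)\cup\{\infty\}$ and $S^N=(\R^{d-1}\times\R^{n+2})\cup\{\infty\}$, with base points $\infty$. Define
$$g\colon X\to S^N,\qquad((y,s),x)\mapsto(y,sx).$$
A regular value of $g$ has two preimages, which are exchanged by $(s,x)\mapsto(-s,-x)$. This involution preserves orientation because $n$ is odd. So $g$ has degree $2$ for a suitable choice of coordinates on $S^N$. Let
$$c=(g,\mathrm{pr}_2)\colon X\to S^N\times S^{n+1}.$$
By Hopf's degree theorem, applied to the first component, $c$ is homotopic to the composite
$$X\xrightarrow{\text{pinch}}X\vee S^N\xrightarrow{\mathrm{pr}_2\vee2}S^{n+1}\vee S^N\subset S^N\times S^{n+1}.$$
Therefore $c^*U$ is classified by $f_{2\kappa}$.

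As a topological bundle $S(c^*U)$ is identified with $S^d\times Q$, and the lift of its smoothing is $\ell\circ(g\circ(1\times\pi),\mathrm{pr}_2)$. Now consider
$$g_r\colon S^d\times Q\to S^N,\qquad((y,s),(x,v))\mapsto(y,sx+rv)\qquad(0\le r\le\infty).$$
Since $|sx+rv|^2=s^2+r^2$, this is a homotopy relative to $*\times Q$ from $g\circ(1\times\pi)$ to the constant map. Then $\ell\circ(g_r,\mathrm{pr}_2)$ is a homotopy through lifts, relative to $*\times Q$, which ends at $\ell_0\circ\mathrm{pr}_2$. The latter is the lift of the product smoothing of $S^d\times Q$, which is classified by $f_0$. Thus the proposition follows from Theorem \ref{smoothing} with $A=*\times S^{n+1}$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main explicit}]
We use the notation of the previous section with $d=4jp-n-3$, so that $N-1=4jp-3$. Let $\epsilon$ be as in Proposition \ref{epsilon}, and put $\kappa=\epsilon\circ w$.

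By Proposition \ref{epsilon} (1) and \eqref{evaluation}, $\epsilon$ lifts to some $a\in\pi_{4j-1}(\Omega\M(SO(n+1)))$. Let
$$\theta=a\circ w\in\pi_{N-1}(\Omega\M(SO(n+1)))=\pi_N(\M(SO(n+1))).$$
Then $\mathrm{ev}_*(\theta)=\kappa$. For $K=\Homeo^+(S^n)$, the sequence \eqref{evaluation} exhibits $\Omega\M(K)$ as the homotopy fiber of a map from $K$ to a double loop space. The image of $a$ in $\pi_{4j-1}(K)$ is divisible by $p$ by Proposition \ref{epsilon} (2). So $\theta$ is trivial in $\pi_N(\M(K))$ by Proposition \ref{divisible}.

For $0\le i<p$, let $V_i$ be the vector bundle classified by $f_{2i\kappa}\colon X\to BSO(n+1)$. Applying Proposition \ref{Euler} to $i\theta$, we see that $S(V_i)$ and $S(V_0)$ are isomorphic as smooth bundles.

Suppose $V_i\cong V_{i'}$. Both bundles restrict to $T$ over $*\times S^{n+1}$, and $T$ has non-zero Euler number. So the isomorphism preserves orientation. Since $BSO(n+1)$ is simply connected, $f_{2i\kappa}$ and $f_{2i'\kappa}$ are then homotopic as based maps. By Lemma \ref{classification}, $2(i-i')\kappa=\langle b,\tau\rangle$ for some $b\in\pi_d(SO(n+1))$. Hence $i=i'$ by Proposition \ref{epsilon} (3).
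\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As explained in the introduction, (1) follows from Theorem \ref{main explicit}. We prove (2). Let $\phi\colon S(V)\to S(W)$ be an orientation preserving isomorphism of smooth bundles, and glue the disc bundles to obtain
$$P=D(V)\cup_\phi D(W)\to X.$$
The fibers of $P$ are smooth manifolds. So $P$ has a vertical tangent bundle, which is an oriented vector bundle of rank $n+1$. Its pullbacks along the two zero sections are $V$ and $W$, the latter with reversed orientation. Since the rank is odd, multiplication by $-1$ reverses orientation, so the reversal does not change the oriented isomorphism class of $W$. Let $h\colon P\to BSO(n+1)[\frac12]$ be induced by the classifying map of the vertical tangent bundle.

The radial extension of $\phi$ gives a fiberwise homeomorphism $P\cong S(V\oplus\R)$, which takes the zero sections to the poles $(0,\pm1)$. Let $\bar P$ be the quotient of $S(V\oplus\R)$ by the fiberwise antipodal map. Since $n+1$ is odd, $S^{n+1}\to\R P^{n+1}$ is an isomorphism in $\Z[\frac12]$-homology, and hence so is $P\to\bar P$. The space $BSO(n+1)[\frac12]$ is simply connected and its homotopy groups are $\Z[\frac12]$-modules. So by obstruction theory $h$ factors through $\bar P$ up to homotopy. The two poles define the same section of $\bar P$. Therefore the restrictions of $h$ to the two zero sections are homotopic.
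\end{proof}

It remains to prove the corollary. We test the projection with a Samelson product, as is done for pairs of Lie groups in \cite{KiM}.

\begin{proof}[Proof of Corollary \ref{H-map}]
Let $\kappa$ be as in the proof of Theorem \ref{main explicit}. By Proposition \ref{Euler}, $f_{2\kappa}$ and $f_0$ are homotopic as based maps into $B\Diff^+(S^n)$. So Lemma \ref{classification} gives $b\in\pi_d(\Diff^+(S^n))$ such that
$$2\kappa=\langle b,\tau\rangle\quad\text{in }\pi_{N-1}(\Diff^+(S^n)).$$
Suppose that an H-map $r\colon\Diff^+(S^n)\to SO(n+1)$ is a left homotopy inverse of the inclusion. Then $2\kappa=\langle r_*(b),\tau\rangle$ in $\pi_{N-1}(SO(n+1))$, contrary to Proposition \ref{epsilon} (3). A left homotopy inverse on classifying spaces would loop to such an H-map, so the second statement follows.
\end{proof}

\end{document}
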